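# Fractal lifetimes in a linearly stable shear flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional Navier–Stokes equations with a steady sinusoidal force in a nearly cubic periodic cell. The laminar flow is linearly stable at all Reynolds numbers. For every sufficiently large Reynolds number we find such a cell, and a straight line of initial perturbations, on which the lifetime is provably fractal. The amplitudes that have infinite lifetime and are limits of decaying amplitudes form a set of positive Hausdorff dimension. The boundary of the laminar basin contains an invariant set of positive topological entropy. The proof uses neither a truncation nor a computer.

## I. Introduction

In a linearly stable shear flow only perturbations of finite amplitude can persist, and the time they survive varies wildly with that amplitude. Eckhardt and Mersmann [1] examined this in a 19-mode Galerkin model of a sinusoidal shear flow. They found numerically that the lifetime shows no smooth dependence on amplitude even after a magnification by $10^7$, as had been seen in plane Couette flow [2]. They attributed this to a chaotic repeller coexisting with the stable laminar state.

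Later computations have supported this picture. They include other Galerkin models [3], the edge of chaos [4], a homoclinic tangle in plane Couette flow [5], edge states of Kolmogorov flow [6], and a chaotic saddle with a resolved Cantor structure [7]. Rigorous results are fewer. Small perturbations of a stable Kolmogorov flow are known to decay [8]. Non-laminar steady states in plane Couette flow and travelling waves in a pipe have been constructed with computer assistance [9,10]. A transverse homoclinic orbit of the Navier–Stokes equations has also been established [11]. To our knowledge, however, fractal lifetimes have not been proved for any steadily driven shear flow whose laminar state is stable at all Reynolds numbers.

The present work gives such a proof for the full equations. We keep the sinusoidal profile and the point symmetry of [1]. We replace the free-slip walls by periodicity in the shear direction.

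The mechanism is a bursting form of the self-sustaining process [12]. Two oblique waves drive rolls through their critical layers, as in vortex–wave interaction theory [13,14]. The rolls produce a streak, which amplifies the waves again. If a burst sends the waves almost exactly into their most strongly damped direction, the next burst is delayed, and it can have either sign. The same cancellation produces the cusps of the Lorenz map in the analysis of Fowler and McGuinness [15]. We follow it along intervals of initial conditions, as in the theory of topological horseshoes [16].

Section II introduces the flow and its amplitude equations. Section III states the theorem and derives it from these equations. Section IV proves that they govern the Navier–Stokes solutions for all times. Section V contains some final remarks.

## II. The shear flow

### A. The wave vectors

Write $s=\sin y$ and $c=\cos y$. We consider

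$$\partial_t\mathbf u+\mathbf u\cdot\nabla\mathbf u+\nabla\Pi=\nu\Delta\mathbf u+\nu s\,\mathbf e,\qquad \nabla\cdot\mathbf u=0,\qquad \mathbf e=(1,0,\nu\rho),\tag{1}$$

with zero mean velocity and $Re=1/\nu$. The laminar flow is the parallel flow $s\,\mathbf e$.

The period in $y$ is $2\pi$. The horizontal wave vectors $K=(K_x,K_z)$ are the integer combinations of $K_\pm=(k,\pm b)$, where

$$\frac{b^2-k^2}{b^2+k^2}=\theta=-4g,\qquad k^2+b^2=1+(\gamma-1)\,\nu\sqrt{\frac{2}{1-\theta}},\qquad \rho=\gamma^{-3}.\tag{2}$$

**We first choose $g>0$ small, then $\gamma$ large, and then $\nu$ small.** The cell is close to a cube, with the flow close to a face diagonal.

We call the four vectors $\pm K_+,\pm K_-$ *critical*. All other nonzero wave vectors have $|K|^2\ge3/2$. Those with $K_x=0$ are multiples of $(0,\beta)$, where $\beta=2b$. In formulas for the limit $\nu\to0$, the numbers $k,b,\beta$ take their limiting values.

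### B. The equations of motion

A perturbation with wave vector $K\ne0$ is determined by its $y$-component $v$ and its component $h$ along $\hat K^\perp=(-K_z,K_x)/|K|$. Its component along $K$ is $iv'/|K|$, where a prime denotes $\partial_y$. Put

$$\alpha=\mathbf e\cdot K,\qquad \zeta=\Delta v,\qquad \omega=(\Delta+1)v,\qquad \mathcal A=i\alpha s-\nu\Delta .$$

We denote the linearized operator by $L$. With a force $F$, the linearized equations are

$$\partial_t\zeta+i\alpha s\,\omega-\nu\Delta\zeta=f[F]:=-|K|^2F_y-(iK\cdot F)',\tag{3}$$

$$\partial_th+\mathcal Ah=-(\mathbf e\cdot\hat K^\perp)\,c\,v+F\cdot\hat K^\perp.\tag{4}$$

Expand in $e^{iny}$, and put $e_n=1/(|K|^2+n^2)$ and $d_n=1-e_n$. Then $\omega_n=d_n\zeta_n$, and the inviscid, unforced part of (3) reads

$$d\zeta_n/dt=\tfrac\alpha2(\omega_{n+1}-\omega_{n-1}).\tag{5}$$

This conserves $\sum d_n|\zeta_n|^2$, which is positive definite because $|K|>1$. For $F=0$ and any positive viscosity, $v$ therefore decays exponentially, and by (4) so does $h$. The mode $K=0$ obeys the heat equation. Thus *with the cell and $\mathbf e$ held fixed, the laminar flow is linearly stable at every Reynolds number.* This is the classical energy–enstrophy argument.

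### C. Symmetry and scaling

We work in the invariant subspace $\mathbf u(-\mathbf x)=-\mathbf u(\mathbf x)$. Put $\tau=\nu t$ and $\delta=\nu^{1/3}$, and write

$$\mathbf u=s\,\mathbf e+(\nu U,\nu^2V,\nu^2W)+\delta^5u .$$

The streak $U$ and the rolls $\mathbf V=(V,W)$ do not depend on $x$. The wave $u$ has zero $x$-average, and we denote this average by a bar.

Let $B(u,\tilde u)=-u\cdot\nabla\tilde u$ and $M(w)u=B(w,u)+B(u,w)$. We identify $U$ with $(U,0,0)$ and write $u_\perp=(u_y,u_z)$. Up to pressure gradients,

$$\begin{aligned}
\nu\partial_\tau u&=Lu+\nu M(U)u+\nu^2M(\mathbf V)u+\delta^5\big(B(u,u)-\overline{B(u,u)}\big),\\
\partial_\tau\mathbf V&=\Delta\mathbf V-\rho(s\partial_z\mathbf V+cV\mathbf e_z)-\nu\mathbf V\cdot\nabla\mathbf V-\delta\,\nabla\cdot\overline{u_\perp\otimes u_\perp},\\
\partial_\tau U&=\Delta U-\rho s\partial_zU-cV-\nu\mathbf V\cdot\nabla U-\nu\delta\,\nabla\cdot\overline{u_\perp u_x}.
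\end{aligned}\tag{6}$$

### D. The amplitude equations

The critical layers at $y=0$ and $y=\pi$ are described by

$$\Phi(s)=\int_0^\infty e^{-iks\xi-\nu k^2\xi^3/3}\,d\xi,\qquad \Phi_j=\partial_s^j\Phi .$$

This function solves $(iks-\nu\partial_s^2)\Phi=1$. Integration by parts gives $|\Phi_j|\lesssim D^{-1-j}$, where $D=|s|+\delta$. The leading part of the wave is

$$u_0=\sum_\pm a_\pm(\tau)\,(-b^2c\Phi,\ 1,\ \pm bk\,c\Phi)\,e^{i(kx\pm bz)}+\text{c.c.}$$

Here $a_\pm$ is, by definition, the $y$-average of $v$ in the mode $K_\pm$. The point symmetry makes it imaginary. We write

$$a_\pm=i\Lambda(p\pm q),\qquad X=(p,q)\in\mathbb R^2,\qquad Z=p^2-q^2 .$$

By Plancherel's theorem, $\delta|\Phi|^2$ tends to a positive multiple of the Dirac measure at $s=0$. As a function of $y$, that measure is $\pi^{-1}\sum_n e^{2iny}$. The $zz$-stress of $u_0$ has the coefficient $-2b^2k^2c^2|\Phi|^2\Lambda^2Z$ at $e^{i\beta z}$. The coefficients of $e^{i\beta z}$ in $V$ and $U$ therefore obey, in the limit,

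$$\begin{aligned}
\partial_\tau\Delta V&=\Delta^2V-i\rho\beta s(\Delta+1)V-C_1\Lambda^2Z\sum_{n\ge1}n\sin2ny,\\
\partial_\tau U&=\Delta U-i\rho\beta sU-cV,
\end{aligned}\tag{7}$$

with a constant $C_1>0$. We fix the normalization by $\Lambda^2=2\gamma^2/(kC_1g)$.

Let $\langle f,h\rangle$ be the $y$-average of $fh$, without complex conjugation. The streak acts on the waves through

$$\mathcal L(U)=\big\langle (s-i0)^{-1},\,(2+\theta)U-\theta U''\big\rangle .$$

For the solution of (7), define $S$ and $T$ by

$$\gamma(S+T)=-k\mathcal L(U),\qquad \gamma(S-T)=-k\mathcal L(U^*).$$

Both are real by the point symmetry. The amplitude equations are

$$\frac{dp}{d\tau}=\gamma\big[(S-1)p-Tq\big],\qquad \frac{dq}{d\tau}=\gamma\big[-(S+1)q+Tp\big].\tag{8}$$

We abbreviate them as $dX/d\tau=\gamma\mathsf MX$.

The initial perturbations have three parts.

- The streak is zero.
- The roll is $A$ times the roll that the term $n=1$ in (7) creates from an impulse with $\gamma\int Z\,d\tau=1$.
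- The wave is $u_0+u_1$, with $X(0)=(e^{-\gamma\ell},0)$. The small correction $u_1$ is defined in (17), and initially it does not depend on $A$.

The constants $\ell$ and $A_1$ are fixed in (11), and $A\in[1,A_1]$. These perturbations form a straight segment. They are smooth and of size $O(\nu^{3/2})$ in $L^2$.

Put

$$N_*(\tau)=e^{-\tau/8}+\sup_{\tau'\le\tau}e^{-(\tau-\tau')/8}|X(\tau')| .$$

**Proposition 1.** *Fix $g$ small, $\gamma$ large and $\eta>0$. For small $\nu$ the following holds as long as $|X|\le3$. The solution of (1) is smooth, its $H^1$ distance from the laminar flow is at most $C(\nu)N_*$, and*

$$\Big|X(\tau)-X(\tau')-\gamma\int_{\tau'}^\tau\mathsf MX\Big|\le\eta N_*(\tau)\qquad(0\le\tau-\tau'\le1).$$

*Here $S$ and $T$ are computed from (7) with the actual $X$.*

The proof is given in Section IV.

### E. The response functions

The forcing in (7) corresponds to a force in $H^{-1}$. Parabolic regularity bounds $U$ in $H^3$, where $\mathcal L$ is continuous. Expanding in $\rho$ gives, for $|X|\le3$,

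$$\begin{aligned}
S&=AG^{(1)}(\tau)+\gamma\int_0^\tau G(\tau-\tau')Z\,d\tau'+O(\gamma\rho),\\
T/\rho&=AH^{(1)}(\tau)+\gamma\int_0^\tau H(\tau-\tau')Z\,d\tau'+O(\gamma\rho).
\end{aligned}\tag{9}$$

The superscript $(1)$ denotes the contribution of $n=1$. From now on $t$ denotes a lag in the slow time $\tau$.

We have $2c\sin2ny=\sum_{j=2n\pm1}\sin jy$, and $\mathcal L(\sin jy)=2+\theta+\theta j^2$ for odd $j$. Hence

$$G=\frac{G_0}{g}-4G_1,\qquad (G_0,G_1)=\sum_{n\ge1}\sum_{j=2n\pm1}\frac{n\,(2,\ 1+j^2)}{4n^2+\beta^2}\,J_{nj},\tag{10}$$

where

$$J_{nj}(t)=e^{-\beta^2t}\int_0^te^{-4n^2t'-j^2(t-t')}\,dt' .$$

Put $\kappa=1+\beta^2$, which is less than $3$, and $t_1=g^{3/4}$.

**Lemma 1.** *The following hold, with constants independent of small $g$.*

*(a) $G_0$ and $G_1$ extend continuously to $t=0$, with values $0$ and $1/4$. Near $0$, $G_0$ is increasing and $t\le G_0\lesssim t\ln(1/t)$.*

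*(b) $|G|\lesssim e^{-\kappa t}/g$, and $G\ge G_0/2g$ for $t\ge t_1/2$. For $t\ge1$ we have $G\asymp e^{-\kappa t}/g$ and $|dG/dt|\lesssim G$, and $ge^{\kappa t}G$ converges at the rate $e^{-3t}$.*

*(c) $|H|\lesssim\min(t,e^{-\beta^2t})/g$, and $H\gtrsim e^{-\beta^2t}/g$ for large $t$.*

*The statements for $t\ge1$ also hold for $G^{(1)}$ and $H^{(1)}$, and $G^{(1)}\ge0$.*

*Proof.* As $t\to0$, a Riemann sum gives $G_1\sim\sum2nt\,e^{-4n^2t}\to1/4$. Also $dG_0/dt=\sum_n n^{-1}e^{-4n^2t}+O(1)$, which diverges logarithmically. This proves (a).

All terms in (10) are positive, and the slowest has $n=j=1$. Thus $G_1\lesssim e^{-\kappa t}$ and $G_0\gtrsim\min(t,1)e^{-\kappa t}$. This gives (b).

For (c), write the impulse response as $V^0+i\rho\beta V^1$ and $U^0+i\rho\beta U^1$. Then

$$\partial_t\Delta V^1=\Delta^2V^1-s(\Delta+1)V^0,\qquad \partial_tU^1=\Delta U^1-sU^0-cV^1 .$$

The function $U^1$ is even in $y$. So $gH$ is a positive multiple of the sum of the values of $(2+\theta)U^1-\theta (U^1)''$ at $0$ and $\pi$, with the impulse normalized independently of $g$.

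Each Duhamel step gains a factor $t$ and shifts the wave number by one. The $j$-th coefficient of $U^1$ is therefore $O\big(t^2(1+j)^{-1}e^{-(j-2)_+^2t}\big)$. Summation gives $gH=O(t)$.

For large $t$ the mean of $U^1$ dominates. It has the decay rate $\beta^2$, whereas all other rates are at least $\kappa$. It is forced by $-(U^0_1+V^1_1)/2$, where $U^0_1$ is the coefficient of $\sin y$ in $U^0$ and $V^1_1$ is that of $\cos y$ in $V^1$. The equations give

$$U^0_1<0,\qquad V^1_1=\frac{3+\beta^2}{1+\beta^2}\,U^0_1 .$$

The forcing is thus positive, and it comes from $n=1$ alone. ∎

Finally, we set

$$\ell=2\int_0^\infty G^{(1)},\qquad A_1=(\ell+2)\Big/\int_0^1G^{(1)} .\tag{11}$$

The number $A_1$ stays bounded as $g\to0$.

## III. Dynamics of perturbations

The *lifetime* of a perturbation is the time it needs to enter a small $H^1$ ball in which all perturbations decay. The *basin* of the laminar flow is the open set of perturbations with finite lifetime. A *burst* is a short excursion of $|p|$ to values of order one, and its *sign* is that of $p$.

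**Theorem.** *There are $g$, $\gamma$ and $\nu_0>0$ with the following property. For every $\nu<\nu_0$, the laminar flow in the cell (2) is linearly stable at all Reynolds numbers, and the solutions of (1) satisfy:*

1. *For every sequence $\sigma\in\{+,-\}^{\mathbb N}$ there is an amplitude $A_\sigma\in[1,A_1]$ whose solution is smooth for all times and bursts forever. From the second burst on, the signs are $\sigma_1,\sigma_2,\dots$*
2. *Every $A_\sigma$ has infinite lifetime and is a limit of amplitudes with finite lifetime.*
3. *The set of all $A_\sigma$ has positive Hausdorff dimension.*
4. *The boundary of the basin contains a compact invariant set on which the topological entropy is at least a fixed positive multiple of $\nu$.*

In this section $o(1)$ denotes a quantity that is small in the order of limits fixed after (2).

### A. Bursts and waiting times

Put $\varepsilon=g^2$, $t_b=\gamma^{-1/2}$ and $P=\kappa^{-1}\ln(C_*/g)$, where $C_*$ is a large constant. Let $\tau_0=0$. Given $\tau_n$, define $\tau_{n+1}$ as the time at which

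$$\gamma\int_{\tau_n+t_b}^{\tau}|X|^2=\varepsilon^2,\tag{12}$$

or as $\tau_n+P$ if that comes first.

For $n\ge1$ we call the solution *ready* at $\tau_n$ if $\tau_n-\tau_{n-1}\ge1$ and, at the time $\tau_n$,

$$\tfrac32\le S\le\tfrac52,\qquad \varepsilon/2\le|p|\le g,\qquad |q|\le\gamma^{-2},\qquad pq>0 .$$

Suppose that the solution is ready at $\tau_1,\dots,\tau_n$.

On $[\tau_n,\tau_{n+1}]$ we compare $X$ with the solution $Y$ of the linear equation $dY/d\tau=\gamma\mathsf MY$ that has $Y(\tau_n)=X(\tau_n)$. Proposition 1 and Gronwall's inequality give $X-Y=O(\eta)$. The norm $|Y|$ has a positive lower bound independent of $\nu$. So for small $\nu$ the relative error is as small as we wish, and we may argue with (8).

In particular $X\neq0$. The left side of (12) is then strictly increasing, so $\tau_{n+1}$ depends continuously on $A$. The polar angle $\varphi$ of $Y$ obeys

$$d\varphi/d\tau=\gamma(T-S\sin2\varphi).\tag{13}$$

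The bounds on $\gamma\int Z$ obtained next keep $T=O(\rho)$. Hence the cone $\mathcal C=\{|q|\le|p|\}$ is forward invariant while $S$ has a positive lower bound independent of $\gamma$.

**The burst.** Consider $[\tau_n,\tau_n+t_b]$ in the fast time $\vartheta=\gamma(\tau-\tau_n)$. Since $G(0)=-1$ and $G$ is continuous, (8) and (9) converge as $\gamma\to\infty$ to

$$dp/d\vartheta=(S-1)p,\qquad dS/d\vartheta=-p^2 .$$

This system conserves $p^2+(S-1)^2$. Thus $|p|$ rises to a maximum between $1/2-o(1)$ and $2$, while $S$ falls to

$$S^+=2-S(\tau_n)+o(1).$$

Because $S^+<1$, the amplitude then decays exponentially, and $|X(\tau_n+t_b)|=O(\rho)$. The mass of the burst is

$$m_n=\gamma\int_{\tau_n}^{\tau_n+t_b}Z=S(\tau_n)-S^+\in[0.9,\,3.1].$$

**The waiting time.** By (12), each waiting time carries a mass of at most $\varepsilon^2$. Together these masses contribute $O(g^3)$ to $S$ and to $T/\rho$. Up to $o(1)$, therefore,

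$$S=\sum_{j\le n}m_jG(\tau-\tau_j),\qquad T/\rho=\sum_{j\le n}m_jH(\tau-\tau_j).$$

For $j=0$ we use $m_0=A$ and the kernels $G^{(1)},H^{(1)}$.

Readiness and Lemma 1(b) imply $e^{-\kappa(\tau_j-\tau_{j-1})}\asymp g$. Put $t=\tau-\tau_n$, and let $t_2\geq1$ be a large constant. Lemma 1 gives:

- **(i)** For $t_b\le t\le t_1$, $S=S^++m_nG_0(t)/g+o(1)$.
- **(ii)** For $t_1/2\le t\le t_2$, $S\ge10$.
- **(iii)** For $t_2\le t\le P$, $S$ is within two percent of $\Theta e^{-\kappa t}$, where $\Theta\asymp1/g$. For $C_*$ large, $S<1/4$ at $t=P$.
- **(iv)** For $0\le t\le t_1$, $T\ge\rho$.

To see (iv), note that the earlier bursts contribute $\gtrsim g^{\beta^2/\kappa-1}\ge g^{-1/3}$ to $T/\rho$. The present burst contributes only $O(t_1/g)=O(g^{-1/4})$.

During the waiting time the growth rate of $|X|$ is $O(\gamma/g)$. So (12) gives $|X|^2\lesssim g^3$. In particular, the hypothesis $|X|\le3$ is never violated. Since $S\ge-0.7$, we also have $q=O(\rho)$.

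We need three consequences.

**(α)** *If $\tau_{n+1}<\tau_n+P$, then $Y(\tau_{n+1})\in\mathcal C$.*

To satisfy (12), $|p|$ must rise through $2\gamma^{-2}$. At that moment $Y\in\mathcal C$ and $S\ge0.9$. By (i)–(iii) and the monotonicity of $G_0$, the function $S$ stays bounded away from zero afterwards. So $Y$ stays in $\mathcal C$.

**(β)** *Let $\tau^\flat=\min(\tau_{n+1},\tau_n+t_1)$. If $Y(\tau^\flat)\in\mathcal C$, then $\tau_{n+1}<\tau_n+1$, and $p(\tau_{n+1})$ has the sign of $p(\tau^\flat)$.*

Only the case $\tau^\flat=\tau_n+t_1$ needs an argument. Since $\int_0^{t_1}|S|\,dt=o(1)$, we have $|Y(\tau^\flat)|\ge e^{-\gamma}$. By (ii), $|p|$ then grows at a rate of at least $8\gamma$. It would exceed $g$ before $t=1$.

**(γ)** *If $\tau_{n+1}=\tau_n+P$, then the perturbation decays.*

The past contributes at most $1/4+o(1)$ to $|S|$ at all later times. While $|S|\le1/2$, Proposition 1 gives

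$$|X(\tau)|\le e^{-\gamma(\tau-\tau')/2}|X(\tau')|+C\eta N_*(\tau)\qquad(0\le\tau-\tau'\le1).$$

Iteration shows that $e^{\tau/8}N_*(\tau)$ is at most twice its value at $\tau_{n+1}$. It also shows that the remaining mass is $O(g^3)$. This changes $S$ by $O(g^2)$, so $|S|\le1/2$ persists. Hence $N_*\to0$.

### B. Splitting of intervals

A closed interval of amplitudes is *of generation $n$* if all its solutions are ready at $\tau_1,\dots,\tau_n$, and $S(\tau_n)$ takes the values $3/2$ and $5/2$ at its two ends. The sign of $p(\tau_n)$ is constant on such an interval.

**Extraction.** Suppose that the solutions on an interval are ready up to $\tau_n$, and that $\tau_{n+1}-\tau_n$ varies on it from less than $1$ to $P$. We claim that it contains an interval of generation $n+1$.

Pass to a subinterval on which $\tau_{n+1}-\tau_n\ge1$ and takes the values $1$ and $P$ at the ends. By (ii) and (iii), $S(\tau_{n+1})$ varies from at least $10$ to less than $1/4$. Choose a further subinterval on which it crosses $[3/2,5/2]$ without leaving it. There (12) holds, and $S\ge1.4$ on $[\tau_n+t_1,\tau_{n+1}]$.

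By (α) and (β) and their proofs, $|p|\le2\gamma^{-2}$ for $t_b\le t\le t_1$. Integrating the equation for $p^2$ from $t_1$ therefore gives $p(\tau_{n+1})^2\ge0.7\,\varepsilon^2$.

On the last unit of time before $\tau_{n+1}$, Lemma 1(c) gives $T\ge\rho$. There $p$ has its final sign whenever $|p|>2\gamma^{-2}$. Also $|p|\ge\varepsilon/4$ on a final stretch of length comparable to $1/\gamma$. Duhamel's formula for $q$ now gives $pq>0$ at $\tau_{n+1}$. This proves the claim.

**The first generation.** For $n=0$ there is a time $t_a>0$, independent of $g$, with $A_1\int_0^{t_a}G^{(1)}\le\ell/2$. Until then $|X|$ is exponentially small in $\gamma$, and $S\ge-O(\gamma^{-2})$. Afterwards (ii) and (iii) hold. By (13), $\varphi=o(1)$ throughout.

For $A=1$ the choice of $\ell$ keeps $X$ exponentially small, so $\tau_1=P$. For $A=A_1$, the inequality $\tau_1\ge1$ would imply $\ln|X(1)|\ge\gamma(1-o(1))$, which is impossible. The extraction argument applies with $t_a$ in place of $t_1$. It yields an interval of generation one.

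**Lemma 2.** *Every interval of generation $n$ contains an amplitude with finite lifetime. It also contains two intervals of generation $n+1$ with opposite signs of $p(\tau_{n+1})$.*

*Proof.* By the symmetry $X\to-X$ of (8), we may assume $p(\tau_n)>0$. Then $0<\varphi(\tau_n)<\pi/4$. We follow the continuously lifted angle $\varphi(\tau^\flat)$ along the interval.

At the end with $S(\tau_n)=3/2$, we have $S\ge0.4$ up to $\tau^\flat$. Thus $|\varphi(\tau^\flat)|\le\pi/4$. Call this amplitude $A_+$.

At the other end $S^+=-1/2+o(1)$. By (iv) and (13), $\varphi$ can cross a multiple of $\pi/2$ only upwards. By (i), $S\le-1/4$ on a time interval whose length is independent of $\gamma$. While $0\le\varphi\le\pi/2$ on this interval,

$$d\varphi/d\tau\ge\gamma\big(\rho+\tfrac14\sin2\varphi\big).$$

So $\varphi$ passes $\pi/2$ within a time $O(\gamma^{-1}\ln\gamma)$.

If $\tau^\flat=\tau_{n+1}$, then (α) gives $\varphi(\tau^\flat)\ge3\pi/4$. Otherwise $S\ge10$ for $t_1/2\le t\le t_1$, and (13) carries $\varphi$ beyond $3\pi/4$ in the same way. By continuity there is an amplitude $A_-$ with $\varphi(\tau^\flat)=3\pi/4$.

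By (β), at $A_\pm$ we have $\tau_{n+1}<\tau_n+1$ and $\pm p(\tau_{n+1})>0$. Hence $p(\tau_{n+1})$ vanishes somewhere between $A_+$ and $A_-$. At every such zero, (α) gives $\tau_{n+1}=\tau_n+P$, and by (γ) the lifetime is finite.

Now apply the extraction argument between $A_+$ and the nearest zero, and between $A_-$ and the nearest zero. ∎

### C. Lifetimes

Given $\sigma$, Lemma 2 provides nested intervals with the prescribed signs. Each contains an amplitude with finite lifetime. Let $A_\sigma$ be a limit point of these amplitudes. It lies in all the intervals, so its solution is ready at every $\tau_n$. This proves statements 1 and 2.

The bursts of these solutions last a time $o(1)$, and consecutive bursts are between $1$ and $P$ apart. In each burst $|p|$ exceeds $0.45$. Wherever $|p|\geq0.2$, the solution is in a burst and $p$ has the sign of that burst.

Suppose that the values of $p$ for two such solutions differ by less than $0.2$ up to $\tau=(n+2)P$. Then their bursts pair off in order, with equal signs. So if $\sigma$ and $\sigma'$ differ within the first $n$ places, the two solutions separate by a fixed distance before that time.

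All these solutions are uniformly bounded in $H^1$. Their $L^2$ distance therefore grows at most exponentially, and

$$|A_\sigma-A_{\sigma'}|\ge C^{-n}$$

for some $C=C(\nu)>1$. Thus $A_\sigma\mapsto\sigma$ is a Hölder map onto the sequence space, which has dimension one in the metric $2^{-n}$. The set of all $A_\sigma$ has dimension at least $\ln2/\ln C$. This is statement 3.

The closure of the union of these orbits is forward invariant. It is compact in $H^1$ by parabolic smoothing. By statement 2 it lies in the boundary of the basin. It contains $2^n$ orbits that separate within the physical time $(n+2)P/\nu$. Its entropy, which equals that of its maximal invariant subset, is therefore at least $\nu\ln2/P$. This is statement 4. ∎

## IV. Control of the remaining modes

We now prove Proposition 1. Constants may depend on $g$ and $\gamma$, except for those called $C_0$. The symbol $o(\cdot)$ now refers to $\nu\to0$, and $\|\cdot\|$ is the $L^2$ norm in $y$.

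Fix a final time $\tau_f$. For $m=2$ or $\infty$, put

$$|f|_m=\sum_K\big\|e^{-(\tau_f-\tau)/4}f_K\big\|_{L^m(0,\tau_f;L^2_y)} .$$

A second subscript indicates another norm in $y$. Let $a=(a_+,a_-)$ and

$$N=|a|_2+|a|_\infty+e^{-\tau_f/4}\lesssim N_*(\tau_f).$$

Our estimates are uniform in $\tau_f$. In a product we may therefore bound one factor by its unweighted supremum in time. We also use

$$\|r\|_*=|r|_2+|\partial_xr|_2+\delta|\nabla r|_2+\delta^{3/2}|r|_\infty+\delta^3|\nabla r|_\infty .$$

Interpolation gives $|r|_{\infty,L^\infty}\lesssim\delta^{-9/4}\|r\|_*$.

### A. Linear estimates

The first lemma is a variant of the resolvent estimates in [8].

**Lemma 3.** *Let $|\alpha|\gtrsim1$, and let $\nu\partial_\tau h+\mathcal Ah=f+cf_1$ with zero initial data. Then*

$$|h|_2\lesssim(\nu|\alpha|)^{-1/2}|f|_2+(\nu\alpha^2)^{-1/3}|f_1|_2,\qquad |ch|_2\lesssim(\nu\alpha^2)^{-1/3}\big(|f|_2+|f_1|_2\big).$$

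*For bounded $K$, the solution of $\mathcal Ah=f$, or of $(\mathcal A-\nu)h=f$, satisfies*

$$\|h\|+\delta\|h'\|\lesssim\delta^{-1}\|f\|,\qquad \|h\|_{L^1}\lesssim\delta^{-1/2}\|f\|,\qquad \|h\|\lesssim\delta^{-1/2}\|f\|_{L^\infty}.$$

*Proof.* Take the Laplace transform in time and divide by $|\alpha|$. It suffices to treat

$$\big(i(s-\mu)-\tilde\nu\partial_y^2+d\big)h=f,$$

with $\tilde\nu=\nu/|\alpha|$, $\mu$ real and $d\ge0$. The case $|\mu|>2$ is immediate. Otherwise put

$$\Gamma^2=|1-\mu^2|+\tilde\nu^{1/2},\qquad l=(\tilde\nu\Gamma^2)^{1/3}\le\Gamma^2 .$$

The set $I=\{|s-\mu|\le l\}$ has measure $\lesssim l/\Gamma$, and $|c|\lesssim\Gamma$ on it.

Testing with $h$ gives $\tilde\nu\|h'\|^2\le\|f\|\|h\|$. Next, test with $h$ times $(s-\mu)/l$ clipped to $[-1,1]$. This gives

$$\int_{I^c}|s-\mu||h|^2\lesssim\|f\|\|h\|+(l^2/\Gamma)\|h\|\|h'\| .$$

On $I$ use $\|h\|_{L^\infty}^2\lesssim\|h\|^2+\|h\|\|h'\|$. Together these inequalities yield

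$$l\|h\|\lesssim\|f\|,\qquad \int|s-\mu||h|^2\lesssim\|f\|^2/l .$$

Now $l\ge\tilde\nu^{1/2}$ and $c^2\lesssim\Gamma^2+|s-\mu|$. Hence $\|h\|\lesssim\tilde\nu^{-1/2}\|f\|$ and $\|ch\|\lesssim\tilde\nu^{-1/3}\|f\|$. The bound on $h$ for the force $cf_1$ follows by duality.

For $\mu=0$ and bounded $K$ we have $l\asymp\delta$. Testing with $sh$ gives $\|sh\|\lesssim\|f\|$. Therefore $\|h\|_{L^1}\lesssim\delta^{1/2}\|h\|+\delta^{-1/2}\|sh\|$. The last bound of the lemma follows by duality. ∎

Let $F^p$ denote the components $F_y$ and $K\cdot F$ of a force in the critical modes.

**Lemma 4.** *Let $r$ have zero $x$-average and zero initial data, and solve*

$$\nu\partial_\tau r=Lr+F+\lambda\mathbf e_y .$$

*Here $\lambda(\tau)$ is independent of $y$ and is present only in the critical modes, where $r_y$ is required to have zero $y$-average. Then*

$$\|r\|_*\lesssim\delta^{-14/5}|F|_2,\qquad |\lambda|_2\le C_0\delta^{-3/2}|F^p|_2 .$$

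*In the critical modes, also $|\Delta r_y|_\infty\lesssim\delta^{-3}|F|_2$.*

*Proof.* We work mode by mode. For $|K|>1/\nu$ the ordinary energy estimate suffices. Otherwise $1\lesssim|K_x|\lesssim|\alpha|\lesssim|K|$.

In a critical mode $\zeta_0=0$, and we redefine $d_0=0$. In every mode, $d_n\ge1/3$ for the indices that occur. The conserved form of Section II B gives

$$|\zeta|_\infty+|\nabla\zeta|_2\lesssim|K|\nu^{-1}|F|_2 .\tag{14}$$

We add a positive commutator estimate, of a type familiar for Jacobi matrices [17]. Put

$$Q=\sum_n d_nd_{n+1}\xi_n\operatorname{Re}(\zeta_n\zeta_{n+1}^*),\qquad \xi_{-1-n}=-\xi_n .$$

Under (5), the rate of change of $Q$ in physical time is $-\alpha/2$ times

$$\sum_n(d_{n+1}\xi_n-d_{n-1}\xi_{n-1})|\omega_n|^2+d_n(\xi_n-\xi_{n-1})\operatorname{Re}(\omega_{n-1}\omega_{n+1}^*).\tag{15}$$

In a critical mode take $\xi_n=1$ for $n\ge0$. The cross terms vanish, and $d_{n+1}-d_{n-1}\gtrsim e_n^2$ for $n\ge1$.

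In the other modes take $\xi_n-\xi_{n-1}=e_n/d_n$. Bound each cross term by the mean of the two squares. The coefficient of $|\omega_n|^2$ is then at least

$$(e_n-e_{n+1})(\xi_n+\tfrac12)+(e_{n-1}-e_n)(\xi_{n-1}-\tfrac12)\ge e_n^2 .$$

For $n\ge1$ this inequality follows from $\xi_n\ge(n+\frac12)e_n$, $\xi_{n-1}\ge(n-\frac12)e_n$ and $e_n-e_{n+1}=(2n+1)e_ne_{n+1}$. The case $n=0$ follows from $\xi_0\ge e_0/2$. Negative $n$ follow by symmetry.

In both cases (15) is $\gtrsim\|v\|^2$, and $|\xi_n|\lesssim1/|K|$. The viscous and forcing terms in the derivative of $Q$ are controlled by (14). Thus

$$|v|_2\lesssim\min\Big\{\Big(\frac{|K|}{\nu|\alpha|}\Big)^{1/2},\ \frac1{\nu|K|^2}\Big\}|F|_2\lesssim\nu^{-3/5}|\alpha|^{-2/5}|F|_2 .\tag{16}$$

In a critical mode only $F^p$ enters these bounds, and the constants do not depend on $\gamma$. The equation for $n=0$ gives $|\lambda|\lesssim\|v\|+\|F^p\|$, which is the bound on $\lambda$.

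Interpolation between (14) and (16) gives

$$|\nabla v|_2\lesssim\min\{(\nu|K|)^{-1},\ \nu^{-11/15}|K|^{1/3}\}|F|_2\lesssim\nu^{-4/5}|F|_2 .$$

Now apply Lemma 3 to (4). For the direct forcing use also the viscous bound $(\nu|K|^2)^{-1}$. The result is

$$|\alpha h|_2\lesssim\nu^{-2/3}|F|_2+(|\alpha|/\nu)^{1/3}|v|_2\lesssim\delta^{-14/5}|F|_2 .$$

The energy inequality $\nu|\nabla h|_2^2\lesssim|F|_2|h|_2+|v|_2|ch|_2$ gives the same bound for $\delta|\nabla h|_2$. This controls the first three terms of $\|r\|_*$.

Finally, regard the equation as a forced Stokes equation. Then

$$|\nabla r|_\infty+|\partial_\tau r|_2\lesssim\nu^{-1}\big(|F|_2+|\alpha r|_2+|\lambda|_2\big).$$

Together with $|r|_\infty^2\lesssim|r|_2|\partial_\tau r|_2$, this bounds the last two terms. ∎

### B. The critical layers

Split the streak as $U=U^\flat+U^\sharp+\nu U^r$. The sum $U^\flat+U^\sharp$ solves the third equation of (6) without its last two terms, with zero initial data. The part $U^\flat$ contains the wave numbers $\pm\beta$, and $U^\sharp$ contains the others. In this subsection $U$ denotes the coefficient of $e^{i\beta z}$ in $U^\flat$, and

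$$U_c=|U(0)|+|U(\pi)| .$$

At each instant we define the correction $u_1$ by

$$(L+\nu)u_1+Lu_0+\nu M(U^\flat)u_0+\delta^5\big(B(u_0,u_0)-\overline{B(u_0,u_0)}\big)+\lambda_1\mathbf e_y=0 .\tag{17}$$

The constraint and the multiplier are as in Lemma 4. Only finitely many modes occur.

With the shift by $\nu$, equation (3) becomes local:

$$\mathcal A\omega=f-|K|^2\lambda_1 .$$

Put $\chi=\mathcal A^{-1}1$. The constraint $\langle1,\omega\rangle=0$ gives $|K|^2\lambda_1\langle\chi,1\rangle=\langle\chi,f\rangle$. In the mode $K_+$, direct substitution gives

$$f=a_+\big[i\alpha s(|K|^2-1)+\nu|K|^4\big]+\nu a_-\big[ik(|K|^2U+U'')+4b^2k^2(c\Phi U)'\big].\tag{18}$$

The other modes with $K_x=k$ have forcings of the same form. In the modes with $K_x=2k$, the forcing is $O(\delta^5D^{-3})$. Modes with $K_x<0$ follow by conjugation.

**One-sided spectra.** In the variable $s$, each product $\Phi_i\Phi_j$ is the Fourier transform of a function supported in $\xi\ge0$ and bounded by $C\xi^{i+j+1}$. These products are therefore bounded as distributions. For $\Phi^2$ the bound is $\xi e^{-\nu k^2\xi^3/12}$. Hence $\|\Phi^2\|_{H^{-1}}\lesssim\delta^{-1/2}$. Dominated convergence gives

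$$ik\Phi\to(s-i0)^{-1}\ \text{ in }H^{-1},\qquad -k^2\Phi^2\to(s-i0)^{-2}\ \text{ in }H^{-2}.\tag{19}$$

For a family of functions depending on $\nu$, write $f=o_+(l)$ if $\|f\|\lesssim l$ and

$$\langle\psi\Phi_j,f\rangle=o(l\,\delta^{-1/2-j})$$

for all $j\ge0$ and all smooth $\psi$. Thus the pairing is smaller than the Cauchy–Schwarz bound.

By density this extends to continuous $\psi$, uniformly on bounded subsets of $H^1$. So the property survives multiplication by such functions. It holds whenever $\|f\|=o(l)$. By the preceding paragraph,

$$\Phi_j=o_+(\delta^{-1/2-j}),\qquad s^j\Phi_j=o_+(\delta^{-1/2}).$$

For bounded $K$ with $K_x=k$, differentiation of the equation for $\Phi$ gives

$$\mathcal A(\psi\Phi_{j+1})=-ik(j+1)\psi\Phi_j+O_{L^2}(\delta^{1/2-j}).\tag{20}$$

Since $\mathcal A$ is symmetric for $\langle\cdot,\cdot\rangle$, it follows that $f=o_+(\delta l)$ implies $\mathcal A^{-1}f=o_+(l)$. The same is true for $\mathcal A-\nu$.

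Both $\mathcal A\Phi-1$ and $\mathcal A(c\Phi)-c$ are $\nu$ times sums of smooth multiples of $s^j\Phi_j$ with $j\le2$. In particular,

$$\chi-\Phi=o_+(\delta^{3/2}),\qquad \|(\chi-\Phi)'\|\lesssim\delta^{1/2},\qquad \langle\chi,1\rangle\to1/k .$$

**Bounds on $u_1$.** Let $a$ be bounded, and let $U$ be bounded in $H^2$. We have

$$\langle\Phi,(c\Phi U)'\rangle=\tfrac12\langle\Phi^2,(cU)'\rangle .$$

Hence $|\lambda_1|\lesssim\delta^{5/2}$. Choose $\psi\in\operatorname{span}(1,c)$ to match the coefficient of $\nu\Phi_1$ in (18) at $0$ and $\pi$. Then

$$f-|K|^2\lambda_1=\nu\psi\Phi_1+O_{L^2}(\delta^{5/2}),\qquad |\psi|\le C_0|a|U_c .$$

Use (20), Lemma 3 and $(\Delta+1)(\psi\Phi)=\psi\Phi_2+O(D^{-2})$. The $y$-component of $u_1$ is then

$$v=\frac{i\nu}{2k}\psi\Phi+v^*,\qquad \|v^*\|_{W^{1,\infty}}\lesssim\delta^2,\qquad \|(v^*)''\|\lesssim\delta^{3/2}.\tag{21}$$

For $K_x=2k$ the same holds with $\psi=0$.

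In (4), the forcing is $o_+(\delta^{5/2})$ apart from a multiple of $cv^*$. That term is handled by the $L^\infty$ bound of Lemma 3, and by differentiating the equation. Its pairing with a smooth multiple of $\Phi_{j+1}$ is $O(\delta^{3/2-j})$, by one integration by parts. So (20) applies to it as well. We obtain

$$\|u_1\|+\delta\|\nabla u_1\|\lesssim\delta^{3/2},\qquad u_1=o_+(\delta^{3/2})\ \text{ in the modes with }K_x=k .\tag{22}$$

The field $u_1$ is linear in $a$, in $aU$, and in the products of two amplitudes. The same bounds therefore hold for $\partial_\tau u_1$, with the factor $|\partial_\tau a|+|a|\,\|\partial_\tau U\|_{H^2}$.

**The multiplier.** Now let $U$ be bounded in $H^3$. In the second part of (18), replacing $\chi$ by $\Phi$ changes $\langle\chi,f\rangle$ by $o(\nu)$. We also have $\langle\chi,i\alpha s\rangle\to1$ and

$$\langle(s-i0)^{-2},(cU)'\rangle=\langle(s-i0)^{-1},U''-U\rangle .$$

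With (2), (19) and $2b^2\to1+\theta$, this gives

$$\lambda_1=\nu\big[\gamma a_++k\mathcal L(U)a_-\big]+o(\nu)|a| .\tag{23}$$

In the mode $K_-$, exchange $a_+$ with $a_-$ and replace $U$ by $U^*$.

### C. The remainder

Let $u_2$ be the horizontal field in the critical modes that solves

$$\nu\partial_\tau u_2+\mathcal Au_2=-\nu\partial_\tau(u_0)_{\rm horizontal},\qquad u_2(0)=0 .$$

Its forcing is a multiple of $\nu c\Phi\,\partial_\tau a$. Apply Lemma 3 and the energy and Stokes estimates above to $u_2$. Apply Lemma 3 also to $su_2$, noting that $s\Phi$ is bounded. This gives

$$\|u_2\|_*\le C_0\delta^{3/2}|\partial_\tau a|_2,\qquad |su_2|_2\lesssim\delta^2|\partial_\tau a|_2 .\tag{24}$$

Write $u=u_0+\tilde u$ with $\tilde u=u_1+u_2+r$, and put $\mathbf w=(U^r,V,W)$. Then $r$ satisfies the hypotheses of Lemma 4 with

$$\lambda=-\lambda_1-\nu\partial_\tau a .\tag{25}$$

After removal of the $x$-average, its force is

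$$\begin{aligned}
F={}&-\nu(\partial_\tau+1)u_1+\nu M(U^\flat)\tilde u+\nu M(U^\sharp)u\\
&+\nu^2M(\mathbf w)u+\delta^5\big[M(u_0)\tilde u+B(\tilde u,\tilde u)\big].
\end{aligned}\tag{26}$$

Define

$$E=|\partial_\tau a|_2+\delta^{-9/2}|F|_2+|\mathbf w|_\infty+|\nabla\mathbf w|_2+\delta^{3/2}|\nabla\mathbf w|_\infty .$$

We assume $E\le\delta^{-1/100}$ up to the time $\tau_f$, and we show that $E\lesssim N$. By continuity the latter bound then holds for as long as $|X|\le3$. Put $N'=N+\delta^{1/6}E$.

**Rolls and streaks.** The terms with $\rho$ in (6) are small perturbations of the Laplacian. We may therefore use the standard maximal regularity estimates of the heat equation, mode by mode.

The assumption on $E$ bounds $U^\flat$ in $H^2$ by $C\delta^{-1/100}$. So (22), (24) and Lemma 4 give $\|\tilde u\|_*\lesssim\delta^{3/2}(N+E)$, at first with an additional factor $\delta^{-1/100}$. That factor disappears once (27) is known.

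The stress $\delta\,\overline{u_0\otimes u_0}$ contains only the wave numbers $0$ and $\pm\beta$. Its divergence is $O(N)$ in $L^2H^{-1}$, because $\delta\|\Phi\|^2\lesssim1$ and the terms differentiated in $y$ are $O(\delta^{1/2})$.

The rest of the stress is $O(\delta^{3/2}(N+E))$ in $L^2L^2$ and $O(\delta^2(N+E))$ in $L^2L^1$. The divergence of the whole stress is $O(\delta^{-3/2}N')$ in $L^2L^2$.

The term $\nu\mathbf V\cdot\nabla\mathbf V$ is $O(\nu E^2)$ in $L^2H^{-1}$, and $O(\delta^{3/2}E^2)$ in $L^2L^2$. We estimate first $\mathbf V$, then $U^\flat$ and $U^\sharp$, and then $U^r$. This yields

$$|\mathbf w|_\infty+|\nabla\mathbf w|_2+\delta^{3/2}|\nabla\mathbf w|_\infty+|U^\flat|_{\infty,H^3}+|\partial_\tau U^\flat|_{2,H^2}\lesssim N',\tag{27}$$

$$|U^\sharp|_{2,H^2}+|U^\sharp|_{\infty,H^1}\lesssim\delta^2(N+E).\tag{28}$$

For $U^\flat$ we used $V'=-i\beta W$, which puts its forcing in $L^2H^2$. For (28) we used the $L^2L^1$ bound on the stress. It gives an $L^2L^2$ bound on the higher harmonics of the rolls.

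Moreover, $\delta|\Phi|^2$ converges in $H^{-1}$. The same estimates therefore show that $U^\flat$ differs from the solution of (7) by $o(1)N'$ in $L^\infty H^3$. For $\rho=0$ that solution vanishes at $0$ and $\pi$. Hence

$$U_c\le C(g)\rho\Lambda^2+o(1)\le C(g)/\gamma .\tag{29}$$

**The terms of $F$.** Lemma 4 gives

$$|\nu M(U^\flat)r|_2+|\delta^5M(u_0)r|_2\lesssim\delta^3\|r\|_*\lesssim\delta^{1/5}|F|_2 .$$

The next table lists further small terms. Each bound is to be multiplied by $N+E$, and by at most $\delta^{-1/100}$.

| Term | Bound | Reason |
|---|---|---|
| $\delta^5M(u_0)(u_1+u_2)$ | $\delta^{11/2}$ | (21), (22), (24), and $(u_0)_y=O(1)$ |
| $\delta^5B(\tilde u,\tilde u)$ | $\delta^{19/4}$ | $\delta^5\delta^{-9/4}\delta^{-1}\Vert\tilde u\Vert_*^2$ |
| $\nu M(U^\sharp)\tilde u$ | $\delta^5$ | (28) |
| $\nu^2M(\mathbf w)u+\nu^2V\partial_yu_0$ | $\delta^5$ | (27) |

All these terms are $o(\delta^{9/2})N+O(\delta^{9/2+1/6})E$. Five terms remain:

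$$\nu M(U^\flat)u_1,\qquad \nu^2V\partial_yu_0,\qquad \nu(\partial_\tau+1)u_1,\qquad \nu M(U^\flat)u_2,\qquad \nu M(U^\sharp)u_0 .\tag{30}$$

The first two are $O(\delta^{9/2}N')$. The last three are $O\big(\delta^{9/2}(N'+|\partial_\tau a|_2)\big)$. For the last term, (28) is used with $\|\tilde u\|_*\lesssim\delta^{3/2}(N'+|\partial_\tau a|_2)$.

The last term has no critical component. The third contributes to $F^p$ only through (21). In the fourth we use $|U^\flat|\le C_0U_c+C|s|$ together with (24). Consequently

$$\delta^{-9/2}|F^p|_2\le CN'+\big(C_0\sup U_c+o(1)\big)|\partial_\tau a|_2 .$$

On the other hand, (23), (25) and Lemma 4 give

$$|\partial_\tau a|_2\le CN'+C_0\delta^{-9/2}|F^p|_2 .$$

By (29), for large $\gamma$ the term with $U_c$ can be absorbed. Thus $|\partial_\tau a|_2\lesssim N'$. It follows that $E\lesssim N'$, and so $E\lesssim N$. This also gives the $H^1$ bound of Proposition 1, and hence smoothness.

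### D. Passage to the limit

By (23) and (25), it remains to show that $\nu^{-1}\int\lambda\,d\tau=o(1)N$ over intervals of length at most one.

Test equation (3) for $r$ with $\chi$. Since $\langle1,\omega\rangle=0$,

$$|K|^2\langle\chi,1\rangle\,\lambda=\langle\chi,f[F]\rangle-\nu(\partial_\tau+1)\langle\chi,\Delta r_y\rangle .$$

By Lemma 4, $|\langle\chi,\Delta r_y\rangle|\lesssim\delta^{-1/2}\delta^{-3}\delta^{9/2}N=\delta N$. The last term is therefore negligible after integration. Up to $o(\nu)N$, the first term equals $\langle c\Phi_1,iK\cdot F\rangle$.

Because $\|\Phi_1\|\lesssim\delta^{-3/2}$, only the terms (30) can contribute at order $\nu$. The first three are $o_+(\delta^{9/2})$, with coefficients that are square integrable in time. So they contribute $o(\nu)N$. The fifth has no critical component.

The fourth contributes $\nu\langle\psi\Phi_1,u_2\rangle+O(\nu\delta^{-1/2}\|u_2\|)$. Here $\psi\in\operatorname{span}(1,c)$ matches a constant multiple of $cU^\flat$ at the two layers. By (20),

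$$\langle\psi\Phi_1,u_2\rangle=\frac{i}{2k}\langle\psi\Phi_2,\mathcal Au_2\rangle+O(\delta^{-1/2}\|u_2\|).$$

Insert the equation for $u_2$. Its forcing contributes $O(\nu)|\partial_\tau a|$, since $\Phi_2\Phi$ is bounded as a distribution. The term $\nu\langle\psi\Phi_2,\partial_\tau u_2\rangle$ can be integrated by parts in $\tau$. By (24) and (27), its integral is

$$O\big(\nu\delta^{-5/2}|u_2|_\infty\big)=O(\delta^{1/2}N).$$

We have shown that, in integrated form and up to $o(1)N$,

$$\partial_\tau a_+=-\gamma a_+-k\mathcal L(U)a_-,\qquad \partial_\tau a_-=-\gamma a_--k\mathcal L(U^*)a_+ ,$$

where $U$ solves (7). These are the equations (8), and Proposition 1 is proved. ∎

## V. Concluding remarks

The fractal lifetimes found numerically in [1] thus occur in the untruncated Navier–Stokes equations, at arbitrarily large Reynolds number, next to a laminar flow that never loses linear stability. Two properties of the critical layers are responsible. The immediate response of the streak opposes the waves and ends a burst. The delayed response is much larger, has the opposite sign, and prepares the next burst. A slight misalignment between flow and cell rotates the wave pair, so that a burst can end on either side of the most strongly damped direction.

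The result has limitations. It concerns a periodic cell, not a channel with walls. The cell depends on the Reynolds number through corrections of order $1/Re$, and the threshold Reynolds number is not explicit. The chaotic motion stays close to the laminar flow and is far from developed turbulence. We have not shown that the invariant set is hyperbolic, and we have not determined the distribution of lifetimes.
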